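# The hydrodynamic limit of dilute Bose gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the compressible Euler equations with pressure $4\pi a n^2$ from the Schrödinger dynamics of a dilute Bose gas in three dimensions. The repulsive potential is fixed and need not be integrable. The error is bounded by a power of the gas parameter uniformly in the number of particles, so the thermodynamic limit may be taken first. The flow may have vorticity and vacuum, and no ergodicity hypothesis is made. The same estimate gives the time-dependent Gross–Pitaevskii equation, for solutions without zeros, in arbitrarily large volumes.

## 1 Introduction

### 1.1 Introduction and result for the Euler equations

The theory of superfluidity has assumed since Landau [La] that a Bose gas at zero temperature moves like an ideal compressible fluid. Deducing this from the Schrödinger equation is an old open problem. One should keep the interaction and the density fixed, let the size of the system tend to infinity, and follow the gas for the time it takes sound to cross it. In this paper we solve the problem for the dilute gas, to leading order in the density.

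For fermions, Nachtergaele and Yau [NY] derived the Euler equations in this limit, assuming among other things ergodicity and a velocity cutoff. Their work extends that of Olla, Varadhan and Yau [OVY] on classical particles with noise. The unconditional results for bosons that we know of concern other limits.

- The Gross–Pitaevskii equation was derived in [ESY, Pi, BOS, BS] for a system of size comparable to the healing length $(\rho a)^{-1/2}$. There $\rho a^3\sim N^{-2}$.
- Chen, Shen, Wu and Zhang [CSWZ] and Chong, Shen and Zhang [CSZ] obtained the Euler equations in joint many-particle and semiclassical limits. These are the closest earlier results. In them the number of healing lengths across the system grows at most like a power of $\log N$, whereas in the thermodynamic limit it grows like $N^{1/3}$.
- Large volumes are treated in [DFPP, PPS, LU] for weak interactions at high density, and Coulomb interactions in the mean-field limit in [GP].

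The statics of the dilute gas is much better understood. The ground state energy density is $4\pi a\rho^2$ to leading order [Dy, LY], and the Lee–Huang–Yang correction is established [YY, FS1, FS2, BBCOS]. Our proof has features in common with the lower bound of Fournais and Solovej [FS2], explained in Section 2.

We consider $N$ bosons on the torus $\Omega=\mathbb R^3/L\mathbb Z^3$, at density $\rho=N/L^3$, with Hamiltonian

$$H=\sum_{i=1}^N-\Delta_i+V,\qquad V=\sum_{i<j}v(x_{ij}).\tag{1.1}$$

Here $x_{ij}$ is the shortest representative of $x_i-x_j$. The operator is defined by its closed quadratic form on $\{\Psi\in H^1: V^{1/2}\Psi\in L^2\}$.

**Assumption 1.1.** The potential $v\ge0$ is radial and $C^1$ on $\mathbb R^3\setminus\{0\}$. For some $c_0\in(0,1)$,

$$v\ge c_0\ \text{ for }|x|\le c_0,\qquad v\le c_0^{-1}|x|^{-4}\ \text{ for }|x|\ge1,\qquad |x||\nabla v|\le c_0^{-1}\big(v+\mathbf 1_{|x|\le1}\big).$$

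After a choice of length unit, this covers every radial $0\le v\in C_c^1$ with $v(0)>0$. It also covers the powers $|x|^{-s}$ with $s\ge4$. The scattering length is defined by

$$8\pi a=\inf_{\omega\in\dot H^1(\mathbb R^3)}\int 2|\nabla\omega|^2+v(1-\omega)^2.$$

Since $v$ is fixed, the gas parameter $\rho a^3$ is a constant multiple of $\rho$.

Let $\Psi_t=e^{-\mathrm itH}\Psi_0$, with $\Psi_0$ normalized and of finite energy. We write $\langle\cdot\rangle$ for expectations in $\Psi=\Psi_t$. The density and the current are

$$\varrho(x)=\sum_i\langle\delta(x-x_i)\rangle,\qquad J(x)=2\sum_i\operatorname{Im}\langle\Psi,\delta(x-x_i)\nabla_i\Psi\rangle .$$

Their relative distance to a fluid with density $n$ and velocity $u$ is

$$\mathsf d(t)=N^{-1}\big(\|\varrho-n\|_{L^1}+\rho^{-1/2}\|J-nu\|_{L^1}\big).$$

For a fluid of energy $\mathcal E_0$, we measure the initial error by

$$\varepsilon_{\rm in}=\mathsf d(0)+\frac{|\langle H\rangle-\mathcal E_0|}{\rho N}.\tag{1.2}$$

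**Theorem 1.2 (The Euler equations).** *Let $v$ satisfy Assumption 1.1. Let $(\mathsf n,\mathsf u)$ be a smooth solution on $[0,T]\times\mathbb R^3/\mathbb Z^3$ of*

$$\partial_s\mathsf n+\operatorname{div}(\mathsf n\mathsf u)=0,\qquad \partial_s\mathsf u+\mathsf u\cdot\nabla\mathsf u+16\pi a\nabla\mathsf n=0,\tag{1.3}$$

*with $\mathsf n\ge0$ and $\int\mathsf n=1$. Put $h=(\rho L^2)^{-1/2}$, $\tau=L\rho^{-1/2}$ and*

$$n(t,x)=\rho\,\mathsf n(t/\tau,x/L),\qquad u(t,x)=\rho^{1/2}\mathsf u(t/\tau,x/L),\qquad \mathcal E_0=\int\big(\tfrac14n|u|^2+4\pi an^2\big)\Big|_{t=0}.$$

*There is a constant $C$, depending only on $v$ and on the solution, such that the following holds for all $N,L$ with $\rho,h\le C^{-1}$. If $\varepsilon_{\rm in}\le1$, then*

$$\sup_{0\le t\le T\tau}\mathsf d(t)\le C\big(\varepsilon_{\rm in}+\rho^{1/14}+h^4\big)^{1/2}.\tag{1.4}$$

*Moreover, there are bosonic initial states with $\varepsilon_{\rm in}\le C(\rho^{1/28}+h^{1/3})$.*

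The particles have mass $1/2$, so (1.3) is the Euler system with pressure $4\pi an^2$. The theorem imposes no relation between $\rho$ and $h$. In particular,

$$\lim_{\rho\to0}\ \limsup_{L\to\infty}\ \sup_{0\le t\le T\tau}\mathsf d(t)=0$$

whenever $\varepsilon_{\rm in}$ vanishes in the same iterated limit.

**Remark 1.3.** We do not identify the limit $L\to\infty$ exactly at a fixed positive density. That would involve the full equation of state, which by [FS2] differs from $4\pi an^2$ by a relative amount at least of order $\rho^{1/2}$. We do not expect the exponent $1/14$ to be sharp. Hard cores violate the last condition of Assumption 1.1 and are not covered. Nothing is claimed after the solution ceases to be smooth.

### 1.2 Result for general flows

The method also applies to flows that vary on the scale of the healing length, in a volume of any size. Let

$$\gamma(x,x')=N\int\Psi(x,x_2,\dots,x_N)\,\overline{\Psi(x',x_2,\dots,x_N)}\,dx_2\cdots dx_N$$

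be the one-particle density matrix.

**Theorem 1.4 (The Gross–Pitaevskii equation in any volume).** *Let $v$ satisfy Assumption 1.1 and let $L\sqrt\rho\ge1$. Let $\phi$ be a smooth solution of*

$$\mathrm i\partial_s\phi=-\Delta\phi+8\pi a|\phi|^2\phi$$

*on $[0,T]\times\mathbb R^3/(L\sqrt\rho\,\mathbb Z^3)$. Suppose that $|\phi|^2$ has mean one, that $|\phi|\ge\Gamma^{-1}$, and that all space-time derivatives of order at most three are bounded by $\Gamma$. Put*

$$\varphi(t,x)=\rho^{1/2}\phi(\rho t,\rho^{1/2}x),\qquad n=|\varphi|^2,\qquad u=2\operatorname{Im}\frac{\nabla\varphi}{\varphi},\qquad \mathcal E_0=\int|\nabla\varphi|^2+4\pi a|\varphi|^4 .$$

*There is $C=C(v,\Gamma,T)$ such that, if $\rho\le C^{-1}$ and $\varepsilon_{\rm in}\le1$, then for $0\le t\le T/\rho$ and all $y\in\mathbb R^3$,*

$$\mathsf d(t)+\frac{1}{N(1+\rho^{1/2}|y|)}\int_\Omega\big|\gamma(x+y,x)-\varphi(x+y)\overline{\varphi(x)}\big|\,dx\le C\big(\varepsilon_{\rm in}+\rho^{1/14}\big)^{1/2}.$$

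*There are bosonic initial states with $\varepsilon_{\rm in}\le C\rho^{1/28}$.*

For example, $\phi$ may be a fixed periodic solution, repeated arbitrarily many times. Both theorems follow from one stability estimate.

**Definition 1.5.** Let $\rho^{-1/2}\le\lambda\le L$ and $\tau=\lambda\rho^{-1/2}$. A *$\Gamma$-regular flow of scale $\lambda$* is a triple of smooth functions $n\ge0$, $m>0$, $u$ on $[0,T\tau]\times\Omega$ such that

$$\partial_tn+\operatorname{div}(nu)=0,\qquad\partial_tm+\operatorname{div}(mu)=0,$$

$$n+\lambda|\nabla n|\le\Gamma\rho,\qquad |u|+|\nabla\log m|\le\Gamma\rho^{1/2},\qquad |\nabla u|+\lambda|\nabla^2u|+\tau|\partial_t\nabla u|\le\Gamma/\tau .$$

For such a flow we set

$$b=\tfrac12\nabla\log m,\qquad q=\operatorname{div}b+|b|^2,\qquad \mathcal R=\partial_tu+u\cdot\nabla u+16\pi a\nabla n-2\nabla q .$$

With $D_i=\nabla_i-b(x_i)-\frac{\mathrm i}2u(x_i)$, the *modulated energy* is

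$$\mathcal M(t)=\sum_i\|D_i\Psi\|^2+\langle V\rangle-8\pi a\int n\varrho+4\pi a\int n^2 .\tag{1.5}$$

Put $\Phi=\frac14|u|^2+q-8\pi an$ and $\mathcal E=\int(\frac14n|u|^2-nq+4\pi an^2)$. Expanding the squares gives

$$\begin{aligned}\mathcal M&=\langle H\rangle-\tfrac12\int u\cdot J+\int\varrho\,\Phi+4\pi a\int n^2\\&=\langle H\rangle-\mathcal E-\tfrac12\int u\cdot(J-nu)+\int(\varrho-n)\Phi.\end{aligned}\tag{1.6}$$

**Theorem 1.6.** *Let $v$ satisfy Assumption 1.1. There is $C=C(c_0,\Gamma,T)$ with the following property. Suppose that $\rho\le C^{-1}$, that $(n,u,m)$ is a $\Gamma$-regular flow, and that $\langle H\rangle\le\Gamma\rho N$. Put*

$$\varepsilon(t)=\frac{|\mathcal M(t)|}{\rho N}+\rho^{1/14}.$$

*Then, for $0\le t\le T\tau$:*

*(a) We have $\mathcal M(t)\ge-C\rho^{1/14}\rho N$ and $\mathsf d(t)\le C\varepsilon(t)^{1/2}$. If in addition $n=|\varphi|^2\ge\rho/\Gamma$ and $b+\frac{\mathrm i}2u=\nabla\varphi/\varphi$, then*

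$$\int_\Omega\big|\gamma(x+y,x)-\varphi(x+y)\overline{\varphi(x)}\big|\,dx\le CN(1+\rho^{1/2}|y|)\,\varepsilon(t)^{1/2}.\tag{1.7}$$

*(b) We have $\varepsilon(t)\le C\big(\varepsilon(0)+\tau^2\rho^{-1}\|\mathcal R\|_\infty^2\big)$.*

*Proof of Theorems 1.2 and 1.4.* For Theorem 1.2, take $\lambda=L$ and let $m$ solve the continuity equation with $m(0)=1$. Then $\mathcal R=-2\nabla q=O(L^{-3})$, so $\tau^2\rho^{-1}\|\mathcal R\|_\infty^2\le Ch^4$. For Theorem 1.4, take $\lambda=\rho^{-1/2}$ and $m=n$. Then $\mathcal R=0$ by Madelung's transformation.

In both cases $\mathcal E=\mathcal E_0$ and $|\Phi|\le C\rho$ at $t=0$. Hence $\langle H\rangle\le C\rho N$, and (1.6) gives $|\mathcal M(0)|\le C\varepsilon_{\rm in}\rho N$. Theorem 1.6 now yields the asserted bounds.

In Appendix A we construct states with $\mathcal M(0)\le C(\rho^{1/14}+h^{2/3})\rho N$ in the first case, and $\mathcal M(0)\le C\rho^{1/14}\rho N$ in the second. By (1.5) they satisfy $\langle H\rangle\le C\rho N$. Part (a) and (1.6) then give $\varepsilon_{\rm in}\le C\varepsilon(0)^{1/2}$, which is the stated bound. ∎

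**Remark 1.7.** If $\mathsf u(0)=0$, the ground state of $H-8\pi a\sum_in(0,x_i)$ minimizes $\mathcal M(0)$. So Theorem 1.2 describes the gas after it is released from the ground state of an external potential.

## 2 Description of the proof

Fournais and Solovej use the scattering solution to write the interaction as a positive square, their $\mathcal Q_4^{\rm ren}$, plus renormalized terms whose size is set by $a$ and not by $\int v$. In [FS2] they keep this square. They show that it is small at low energy, and they use it to estimate terms in which the bare potential survives. Singular potentials are reached by approximation from below, and condensation is needed only locally.

Our argument for the dynamics has similar features, and follows [FS2] in approximating singular potentials from below. In Section 4 we split the energy into a positive square $\mathcal Q$ and a soft renormalized interaction. Our square is a position-space variant that also contains the kinetic energy. In this form it is close to Dyson's lemma [Dy, LY] and to the energy localization in [LS, Pi]. In Section 5 we show that $\mathcal M$ controls both $\mathcal Q$ and the density fluctuations.

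The modulated energy method goes back to Dafermos [Da] and Brenier [Br]. See [LZ, GP, CSWZ] for Schrödinger equations and [GLT] for fluids with quantum pressure. In Section 6 we express $d\mathcal M/dt$ through the microscopic stress, which contains the bare force $\nabla v$.

Here lies the main difficulty. A state whose energy exceeds the minimum by a fraction $\varepsilon$ can have a stress that differs from the pressure by a fraction $\sqrt\varepsilon$. An inequality $\dot\varepsilon\le C\sqrt\varepsilon$ gives no stability. In [OVY, NY] it is ergodicity that allows the stress to be replaced by the pressure. We show instead that the dangerous part of the stress is an explicit time derivative.

To do so, we correct the velocity of each isolated pair of particles. The corrected relative flow dilates the measure $f^2dx$ at a constant rate, where $f$ is the scattering solution. The remaining error is then *linear* in $\mathcal Q$ (Lemma 3.3 and Section 7). Clusters of three or more particles need no correction, because all their energy belongs to $\mathcal Q$. Correctors of a similar kind appear in Varadhan's method for non-gradient systems [Va] and in Pickl's counting functional [Pi].

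Throughout, $C$ depends only on $c_0,\Gamma,T$, and $\rho$ is small. We use the parameters

$$\delta=\rho^{1/14},\qquad \ell=\delta^{-4},\qquad \ell_1=\delta^{-5}.$$

They satisfy

$$\rho\ell^3=\ell_1^2\ell^{-3}=\ell^{-1/2}=\delta^2,\qquad \ell_1^{-3}=\delta\rho,\qquad \ell/\lambda\le\ell_1/\lambda\le\ell_1\rho^{1/2}=\delta^2.\tag{2.1}$$

For a vector field $Y$ and a complex vector $\xi$ we write $DY[\xi]=\operatorname{Re}\sum_{\alpha,\beta}(\partial_\alpha Y_\beta)\bar\xi_\alpha\xi_\beta$.

## 3 Facts about the scattering solution

### 3.1 Potentials with large integral

It suffices to prove Theorem 1.6 for bounded $v$, with constants that do not depend on $\sup v$. To see this, let $v_\nu=v/(1+v/\nu)$ for $\nu\ge1$. These potentials satisfy Assumption 1.1 with $c_0/2$ and increase to $v$.

By monotone convergence of quadratic forms [Si], $a_\nu\to a$ and $e^{-\mathrm itH_\nu}\Psi_0\to\Psi_t$ in $L^2$. The latter sequence is bounded in $H^1$, and its conserved energies converge to $\langle H\rangle$. Thus $\mathcal M_\nu(t)\to\mathcal M(t)$ by (1.6). Also $\mathcal R_\nu\to\mathcal R$ uniformly. This gives (b). Part (a) concerns a single state and passes to the limit directly.

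In Sections 3–8 we therefore assume that $v$ is bounded.

### 3.2 Pointwise bounds

Let $f$ solve $2\Delta f=vf$ with $f\to1$ at infinity. It is radial, positive and non-decreasing, and $r^2f'(r)\to a$ as $r=|x|\to\infty$; see [LSSY, Appendix C]. The lower bound on $v$ gives $a\ge C^{-1}$. Define

$$\kappa=\frac{rf'}{f},\qquad g=\frac{3}{r^3f^2}\int_0^rs^2f(s)^2\,ds\in(0,1],\qquad p=g\kappa .$$

Differentiation gives

$$r\kappa'=\tfrac12r^2v-\kappa-\kappa^2,\qquad rg'=3(1-g)-2p.\tag{3.1}$$

**Lemma 3.1.** *For $r\le1$,*

$$1+\kappa\le C(1+r\sqrt v),\qquad p+r|g'|\le C,\qquad r|p'|\le C(1+\kappa).$$

*For $r\ge1$,*

$$|r\kappa-a|+\kappa+r|\kappa'|+(1-g)+p+r|g'|+r|p'|\le C/r .$$

*Proof.* Let $r\le1$ and $\omega=(1+r^2v/2)^{1/2}\ge1$. Assumption 1.1 gives $r|\omega'|\le C\omega$. By (3.1), the ratio $\vartheta=(1+\kappa)/\omega$ satisfies

$$\omega(1-\vartheta^2)-C\vartheta\le r\vartheta'\le\omega\big(1-\tfrac34\vartheta^2\big)+C\vartheta .$$

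So $\vartheta$ increases where it is small and decreases where it is large. Since $\vartheta(0+)=1$, we get $C^{-1}\le\vartheta\le C$.

The values of $\omega$ on $[r/2,r]$ are comparable. Hence $1+\kappa(s)\ge\theta:=C^{-1}(1+\kappa(r))$ on that interval, and there

$$sf(s)\le rf(r)(s/r)^{\theta}.$$

As $sf(s)$ is increasing, its square has a smaller integral over $[0,r/2]$ than over $[r/2,r]$. It follows that $g\le6/(2\theta+1)\le C/(1+\kappa)$. The bounds for $r\le1$ now follow from (3.1) and $r^2v\le C(1+\kappa)^2$.

For $r\ge1$ we have $(r\kappa)'=\frac12r^2v-\kappa^2\le Cr^{-2}$. Thus $r\kappa\le C$, and then $r\kappa=a+O(1/r)$. Finally,

$$1-g=\frac1{r^3f^2}\int_0^rs^3(f^2)'\,ds\le \frac Cr .$$

The other bounds follow from (3.1). ∎

Let $\chi$ be a smooth, non-increasing function of $r/\ell$ that equals $1$ for $r\le\ell/2$ and $0$ for $r\ge\ell$. For a real $3\times3$ matrix $M$ and $\hat x=x/r$, define

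$$X=\chi\,\frac\kappa r\,\hat x,\qquad U=\tfrac12\chi v-\operatorname{div}X-|X|^2,\qquad z_M=\chi\,(g-1)\,(\hat x\cdot M\hat x)\,x .\tag{3.2}$$

The scattering equation gives $U=-(\partial_r\chi)\kappa/r+\chi(1-\chi)\kappa^2/r^2$. So $U$ is supported in $\ell/2\le r\le\ell$, and

$$0\le U\le C\ell^{-3},\qquad\int U=4\pi a+O(\ell^{-1}).\tag{3.3}$$

For $r\le\ell/2$, (3.1) gives

$$\operatorname{div}z_M=-2p\,(\hat x\cdot M\hat x).\tag{3.4}$$

Put $v^\sharp=v+r^{-2}\mathbf 1_{r\le1}+r^{-4}\mathbf 1_{r>1}$. For $|M|\le1$, Lemma 3.1 yields

$$|z_M|\le C\min(r,1),\qquad |Dz_M|\le\frac C{1+r},\qquad |X|^2+|\nabla\operatorname{div}z_M|^2+|z_M||\nabla v|\le Cv^\sharp .\tag{3.5}$$

Since $v$ is bounded, $\kappa$ and $r\kappa'$ are $O(r^2)$ at the origin. Therefore $z_M$ and $\operatorname{div}z_M$ are Lipschitz.

### 3.3 Two-body inequalities

The first inequality is a rough form of Dyson's lemma. We write $B_\ell$ for the ball of radius $\ell$ about the origin.

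**Lemma 3.2.** *If $G\subset\mathbb R^3$ is star-shaped about $0$ and $W\ge0$ is radial, then*

$$\int_GW|\psi|^2\le C(\|W\|_1+\|W\|_\infty)\int_G|\nabla\psi|^2+v|\psi|^2 .$$

*Moreover, $\int_{B_\ell}v^\sharp|\psi|^2\le C\int_{B_\ell}|\nabla\psi|^2+v|\psi|^2$.*

*Proof.* On $r\le c_0$ use $v\ge c_0$. For $r\ge c_0\ge t$ we have, along each ray,

$$|\psi(r)|\le|\psi(t)|+t^{-1/2}\Big(\int_t^r|\partial_s\psi|^2s^2ds\Big)^{1/2}.$$

Square, average over $t\in[c_0/2,c_0]$, and integrate against $W$. For the last claim, combine this with Hardy's inequality in the unit ball. ∎

The stress of a pair along a vector field $w$ in the relative coordinate is

$$\mathfrak s_w[\psi]=4Dw[\nabla\psi]+2\nabla\operatorname{div}w\cdot\operatorname{Re}(\bar\psi\nabla\psi)-w\cdot\nabla v\,|\psi|^2 .$$

The next lemma is the reason for the choice of $z_M$.

**Lemma 3.3.** *Let $w=Mx+z_M$ and $\widetilde\nabla=\nabla-X$. For $\psi\in H^1(B_\ell)$,*

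$$\Big|\int_{B_\ell}\mathfrak s_w[\psi]-2\operatorname{tr}M\int_{B_\ell} U|\psi|^2\Big|\le C|M|\int_{B_\ell}|\widetilde\nabla\psi|^2+\ell^{-4}|\psi|^2 .$$

*Proof.* We may assume that $\psi$ is smooth and $|M|=1$. Put $P=|\psi|^2$ and $\sigma=\operatorname{div}w+2w\cdot X$. We have

$$\operatorname{Re}(\overline{\partial_\alpha\psi}\,\partial_\beta\psi)=\operatorname{Re}(\overline{\widetilde\nabla_\alpha\psi}\,\widetilde\nabla_\beta\psi)+\tfrac12(X_\alpha\partial_\beta P+X_\beta\partial_\alpha P)-X_\alpha X_\beta P\tag{3.6}$$

and $v=2(\operatorname{div}X+|X|^2+U)+(1-\chi)v$. With $[X,w]=X\cdot\nabla w-w\cdot\nabla X$, these give

$$\begin{aligned}\mathfrak s_w[\psi]={}&4Dw[\widetilde\nabla\psi]+2\nabla\sigma\cdot\operatorname{Re}(\bar\psi\widetilde\nabla\psi)\\&-P\,w\cdot\nabla\big(2U+(1-\chi)v\big)+2\operatorname{div}\big(P\,[X,w]\big).\end{aligned}$$

Indeed, subtract the first three terms on the right from the left side. Because $\partial_\alpha X_\beta$ is symmetric, the coefficient of $\nabla P$ in the difference is $2[X,w]$. The coefficient of $P$ is

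$$2(X\cdot\nabla\operatorname{div}w-w\cdot\nabla\operatorname{div}X)=2\operatorname{div}[X,w].$$

The divergence integrates to zero, since $[X,w]$ is bounded and vanishes on $\partial B_\ell$. The term with $(1-\chi)v$ is $O(\ell^{-4})P$. Integration by parts gives

$$-\int P\,w\cdot\nabla U=\int U\big(\sigma P+2w\cdot\operatorname{Re}(\bar\psi\widetilde\nabla\psi)\big).$$

For $r\le\ell/2$ we have $w\cdot X=p\,(\hat x\cdot M\hat x)$. By (3.4), $\sigma=\operatorname{tr}M$ *exactly* in this region. For $\ell/2\le r\le\ell$, Lemma 3.1 gives

$$|\sigma-\operatorname{tr}M|\le C\ell^{-1},\qquad |\nabla\sigma|+U|w|\le C\ell^{-2}.$$

The claim follows from $|Dw|\le C$, (3.3) and the Cauchy–Schwarz inequality. ∎

## 4 Energy splitting

In Sections 4, 5 and 7 the time is fixed, and $\Psi$ is a normalized state with $\langle H\rangle\le\Gamma\rho N$.

For a pair with $|x_{ij}|<\ell$, let $c_{ij}$ be its midpoint and let $d_{ij}$ be the distance from $c_{ij}$ to the other particles. We call the pair

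- *active* if $|x_{ij}|<\ell$ and $d_{ij}>2\ell$;
- *isolated* if $|x_{ij}|<\ell$ and $d_{ij}\ge3\ell$.

All other pairs, including the distant ones, are *non-isolated*. A particle belongs to at most one active pair. The symbol $\sum_{\rm act}\int$ denotes the sum over $i<j$ of the integral over those configurations in which the pair is active, and similarly for the other types.

For a given pair we use the coordinates $x=x_{ij}$ and $c=c_{ij}$, so that

$$\nabla_x=\tfrac12(\nabla_i-\nabla_j),\qquad\nabla_c=\nabla_i+\nabla_j .$$

Since $d_{ij}$ does not depend on $x$, the results of Section 3.3 apply in the variable $x\in B_\ell$, with $c$ and the other particles fixed.

Let $N_\ell$ be the number of particles that have another particle within distance $4\ell$.

**Lemma 4.1.** *We have*

$$\langle N_\ell\rangle\le C\delta^2N,\qquad\sum_{\rm act}\int|\nabla_x\Psi|^2+\big(v^\sharp+\ell^{-1}(1+r)^{-2}\big)|\Psi|^2\le C\rho N .$$

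*Proof.* Fix all particles except $i$. Apply Lemma 3.2 with $W=\mathbf 1_{r\le4\ell}$ on the Voronoi cell of each $x_j$, intersected with the ball of radius $4\ell$ about $x_j$. Summing over $j$ and $i$ gives $\langle N_\ell\rangle\le C\ell^3\langle H\rangle$. The second bound is Lemma 3.2 in the variable $x$. ∎

Put $X_i=X(x_{ij})$ if $i$ belongs to the isolated pair $\{i,j\}$, and $X_i=0$ otherwise. With $\widetilde D_i=D_i-X_i$, the positive square is

$$\mathcal Q=\sum_i\|\widetilde D_i\Psi\|^2+\sum_{\text{non-iso}}\int v|\Psi|^2+\sum_{\rm iso}\int(1-\chi)v|\Psi|^2 .$$

For a real function $\phi$ on $\Omega$, the renormalized interaction and its modulated version are

$$\mathcal U_\phi=2\sum_{\rm iso}\int\phi(c)\,U(x)|\Psi|^2,\qquad \mathcal W_\phi=\mathcal U_\phi-\int\phi\,(8\pi a\,n\varrho-4\pi a\,n^2).$$

**Lemma 4.2 (Energy decomposition).** *We have $|\mathcal M-\mathcal Q-\mathcal W_1|\le C\delta\rho N$.*

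*Proof.* For an isolated pair,

$$\sum_{k=i,j}\big(|D_k\Psi|^2-|\widetilde D_k\Psi|^2\big)=2X\cdot\nabla_x|\Psi|^2-2|X|^2|\Psi|^2-2X\cdot\big(b(x_i)-b(x_j)\big)|\Psi|^2 .$$

Add $\chi v|\Psi|^2$ and integrate by parts in $x$. By (3.2), the result is $2U|\Psi|^2$ plus the term containing $b$. By (3.5) and Lemma 4.1, that term contributes at most

$$C\rho^{1/2}(\rho N)^{1/2}\langle N_\ell\rangle^{1/2}\le C\delta\rho N .\qquad∎$$

The square controls everything that happens outside the isolated pairs.

**Lemma 4.3.** *We have*

$$\sum_{\text{non-iso}}\int\big(v+\mathbf 1_{r\le1}\big)|\Psi|^2+\sum_{\text{act, non-iso}}\int|\nabla_x\Psi|^2+v^\sharp|\Psi|^2\le C(\mathcal Q+\delta\rho N).$$

*Proof.* For an active non-isolated pair, $X_i=X_j=0$. Hence

$$|\nabla_x\Psi|^2\le C\big(|\widetilde D_i\Psi|^2+|\widetilde D_j\Psi|^2+\rho|\Psi|^2\big).$$

Lemmas 3.2 and 4.1 then bound the second sum. It remains to count the non-active pairs with $r\le1$.

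Fix all particles except $i$. Let $G_i$ be the union of the closed unit balls about those $x_j$, $j\ne i$, that have some $x_k$, $k\ne i,j$, within distance $2\ell+1$. Call $i$ *crowded* if $x_i\in G_i$. Both members of a non-active pair with $r\le1$ are crowded.

A crowded particle has two others within distance $2\ell+2<\frac52\ell$, so it belongs to no isolated pair. Apply Lemma 3.2 on the Voronoi cells of the centres of these balls. This gives

$$\int_{G_i}|\Psi|^2dx_i\le C\int_{G_i}\Big(|\widetilde D_i\Psi|^2+\rho|\Psi|^2+\sum_{j\neq i}v(x_{ij})|\Psi|^2\Big)dx_i .$$

The term with $\rho$ can be absorbed on the left. So the expected number of crowded particles is at most $C\mathcal Q$.

Now tile $\Omega$ by equal cubes $B$ of side between $c_0/4$ and $c_0/2$. Let $n_B$ be the number of crowded particles in $B$. The number of pairs to be counted is at most $C\sum_Bn_B^2$. Since $v\ge c_0$ within a cube, $\langle\sum_Bn_B(n_B-1)\rangle\le C\mathcal Q$. Together with $\langle\sum_Bn_B\rangle\le C\mathcal Q$, this proves the lemma. ∎

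## 5 Lower bound on the modulated energy

Let $\eta$ be the normalized indicator function of the ball of radius $\ell_1$, and put $\zeta=\eta*U/\int U$. This is an even probability density, supported in $|x|\le2\ell_1$ and bounded by $C\ell_1^{-3}$. Let $I$ be the set of particles that have no other particle within distance $4\ell$. Define the smeared empirical density

$$\hat n(x)=\sum_{i\in I}\zeta(x-x_i).$$

**Lemma 5.1.** *If $0\le\phi\le2$ and $|\nabla\phi|\le C/\lambda$, then*

$$\mathcal W_\phi\ge4\pi a\Big\langle\int\phi\,(\hat n-n)^2\Big\rangle-C\delta\rho N .$$

*Proof.* Let $I_i$ be the set of $j\ne i$ such that no particle other than $i$ and $j$ lies within distance $4\ell$ of $x_j$. This set does not depend on $x_i$, and it contains $I\setminus\{i\}$. Put

$$W_i(x)=\sum_{j\in I_i}\phi(x_j)U(x-x_j).$$

The summands have disjoint supports, so $0\le W_i\le C\ell^{-3}$. If $j\in I_i$ and $|x_{ij}|<\ell$, then the pair is isolated. Also $\mathcal U_1\le C\ell^{-3}\langle N_\ell\rangle\le C\rho N$. Replacing $\phi(c_{ij})$ by $\phi(x_j)$ therefore gives

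$$\mathcal U_\phi\ge A-C\delta\rho N,\qquad A:=\Big\langle\sum_iW_i(x_i)\Big\rangle\le C\rho N .$$

Let $\zeta_1=\zeta*\eta$ and

$$A'=\Big\langle\sum_i(W_i*\zeta_1)(x_i)\Big\rangle=\sum_i\iint\zeta_1(y)\,W_i(x_i)\,|\Psi(\dots,x_i+y,\dots)|^2 .$$

By the triangle inequality in this weighted $L^2$ space,

$$|\sqrt{A'}-\sqrt A|\le C\ell^{-3/2}\ell_1\|\nabla\Psi\|\le C\delta(\rho N)^{1/2}.$$

Hence $|A-A'|\le C\delta\rho N$.

We have $U*\zeta_1=(\int U)\,\zeta*\zeta$. Keep only the terms with $i,j\in I$ in $A'$, and add the diagonal terms at a cost $C\ell_1^{-3}N=C\delta\rho N$. This gives

$$A'\ge\Big(\int U\Big)\Big\langle\int\hat n(x)\sum_{j\in I}\phi(x_j)\zeta(x-x_j)\,dx\Big\rangle-C\delta\rho N .$$

The case $\phi=1$ shows that $\langle\int\hat n^2\rangle\le C\rho N$. We may therefore replace $\phi(x_j)$ by $\phi(x)$ and $\int U$ by $4\pi a$, and obtain

$$\mathcal U_\phi\ge4\pi a\Big\langle\int\phi\,\hat n^2\Big\rangle-C\delta\rho N .$$

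Finally,

$$\Big|\int\phi\, n\varrho-\Big\langle\int\phi\, n\hat n\Big\rangle\Big|\le C\rho\langle N_\ell\rangle+C\rho N\,\frac{\ell_1}{\lambda}\le C\delta\rho N .$$

Completing the square proves the lemma. ∎

Lemmas 4.2 and 5.1 give

$$\mathcal Q+4\pi a\big\langle\|\hat n-n\|_2^2\big\rangle\le\mathcal M+C\delta\rho N\le C\varepsilon\rho N.\tag{5.1}$$

Now let $|\phi|\le1$ and $|\nabla\phi|\le C/\lambda$. Applying Lemma 5.1 to $1\pm\phi$, and then Lemma 4.2, we get

$$|\mathcal W_\phi|\le\mathcal W_1+C\delta\rho N\le C\varepsilon\rho N.\tag{5.2}$$

*Proof of Theorem 1.6(a).* The lower bound on $\mathcal M$ is contained in (5.1). For the density we use

$$\|\varrho-\zeta*\varrho\|_1\le2\ell_1\|\nabla\varrho\|_1\le C\ell_1\rho^{1/2}N,\qquad\|\zeta*\varrho-\langle\hat n\rangle\|_1=\langle N_\ell\rangle .$$

By (5.1) and Cauchy–Schwarz, $\langle\|\hat n-n\|_1\rangle\le C\varepsilon^{1/2}N$. Thus $\|\varrho-n\|_1\le C\varepsilon^{1/2}N$.

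Since $b$ and $X_i$ are real, $\widetilde J:=J-\varrho u$ is the sum of the marginals of $2\operatorname{Im}(\bar\Psi\widetilde D_i\Psi)$. Hence

$$\|\widetilde J\|_1\le2(N\mathcal Q)^{1/2},\tag{5.3}$$

and $\mathsf d\le C\varepsilon^{1/2}$ follows.

To prove (1.7), put $F=\rho^{1/2}\Psi/\varphi(x_1)$. Then $|F|$ is comparable to $|\Psi|$, and

$$\nabla_1F=\rho^{1/2}\varphi(x_1)^{-1}\widetilde D_1\Psi+X_1F .$$

By the symmetry of $\Psi$, we have $\|\nabla_1F\|^2+\|X_1F\|^2\le C\rho$ and $\|\widetilde D_1\Psi\|^2\le C\varepsilon\rho$.

Split $X_1F$ according to whether the distance from $x_1$ to its partner exceeds $\delta^{-3}$. By Lemma 3.2, the far part has squared norm at most $C\delta^3\rho$. As a function of $x_1$, the near part is supported in a union $S$ of balls of radius $\delta^{-3}$ whose centres are $2\ell$-separated. So $\eta*\mathbf 1_S\le C\delta^3$. By Cauchy–Schwarz, the convolution in $x_1$ satisfies $\|\eta*(X_1F)\|^2\le C\delta^3\rho$.

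Writing $F_y$ for the translate of $F$ by $y$ in $x_1$, we conclude that

$$\|F_y-F\|\le2\|F-\eta*F\|+|y|\,\|\eta*\nabla_1F\|\le C(1+\rho^{1/2}|y|)\,\varepsilon^{1/2}.$$

The function in (1.7) equals

$$\varphi(x+y)\overline{\varphi(x)}\Big[\frac N\rho\int(F_y-F)\bar F\,dx_2\cdots dx_N+\frac{\varrho(x)}{n(x)}-1\Big],$$

with $x_1=x$. Its $L^1$ norm is at most $CN\|F_y-F\|+C\|\varrho-n\|_1$. ∎

## 6 Time derivative of the modulated energy

For a real vector field $Y$ on $\Omega^N$, put

$$\mathcal A(Y)=\operatorname{Im}\int\bar\Psi\,Y\cdot\nabla\Psi,$$

$$\mathcal S(Y)=\int2DY[\nabla\Psi]+\nabla\operatorname{div}Y\cdot\operatorname{Re}(\bar\Psi\nabla\Psi)-Y\cdot\nabla V\,|\Psi|^2 .$$

The fields used below are $C^1$ in time, $Y$ and $\operatorname{div}Y$ are Lipschitz, and $Y\cdot\nabla V$ is bounded. For such fields the momentum balance is

$$\frac d{dt}\mathcal A(Y)=\mathcal A(\partial_tY)+\mathcal S(Y).\tag{6.1}$$

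For $\Psi_0\in H^2$, this follows by integrating $2\operatorname{Re}\langle H\Psi,(Y\cdot\nabla+\frac12\operatorname{div}Y)\Psi\rangle$ by parts. It extends to $\Psi_0\in H^1$ because its time-integrated form is continuous in $H^1$.

Define the modulated stress

$$\Sigma=2\sum_i\int Du(x_i)[D_i\Psi]-\Big\langle\sum_{i<j}\big(u(x_i)-u(x_j)\big)\cdot\nabla v(x_{ij})\Big\rangle .$$

**Lemma 6.1.** *We have*

$$\frac{d\mathcal M}{dt}=-\Sigma+\int\operatorname{div}u\,\big(8\pi a\,n\varrho-4\pi a\,n^2\big)-\frac12\int\mathcal R\cdot\widetilde J .$$

*Proof.* Let $Y=(u(x_1),\dots,u(x_N))$, so that $\mathcal A(Y)=\frac12\int u\cdot J$. Write $D_t=\partial_t+u\cdot\nabla$, and sum over repeated indices. The continuity equation for $m$ gives

$$D_tb_\alpha=-\tfrac12\partial_\alpha\operatorname{div}u-(\partial_\alpha u_\beta)b_\beta .$$

It follows that

$$D_tq=-\tfrac12\Delta\operatorname{div}u-\partial_\alpha\big((\partial_\alpha u_\beta)b_\beta\big)-\partial_\beta\big((\partial_\alpha u_\beta)b_\alpha\big)-2(\partial_\alpha u_\beta)b_\alpha b_\beta .$$

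Insert $\nabla_i=D_i+b+\frac{\mathrm i}2u$ in $\mathcal S(Y)$. As in (3.6), the terms containing $b$, together with the term containing $\nabla\operatorname{div}Y$, add up to

$$\int(\partial_\alpha u_\beta)\big(b_\alpha\partial_\beta\varrho+b_\beta\partial_\alpha\varrho-2b_\alpha b_\beta\varrho\big)+\tfrac12\nabla\operatorname{div}u\cdot\nabla\varrho=\int\varrho\,D_tq .$$

Therefore

$$\mathcal S(Y)=\Sigma+\int\tfrac12\widetilde J\cdot\big(u\cdot\nabla u+\tfrac12\nabla|u|^2\big)+\varrho\,\big(\tfrac14u\cdot\nabla|u|^2+D_tq\big).$$

We also have

$$\mathcal A(\partial_tY)=\tfrac12\int\partial_tu\cdot(\widetilde J+\varrho u),\qquad\frac d{dt}\int\varrho\,\Phi=\int\varrho\,D_t\Phi+\widetilde J\cdot\nabla\Phi ,$$

as well as $D_tn=-n\operatorname{div}u$ and $\frac d{dt}\int n^2=-\int n^2\operatorname{div}u$.

Now differentiate the first line of (1.6), using (6.1) and the conservation of $\langle H\rangle$. The coefficient of $\widetilde J$ is $-\frac12\mathcal R$, and the coefficient of $\varrho$ is $8\pi a\,n\operatorname{div}u$. ∎

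## 7 The control of the stress

For each pair, let $M$ be the Jacobian matrix of $u$ at $c_{ij}$, so that $Mx=(x\cdot\nabla)u(c_{ij})$. Let

$$\theta_{ij}=\min\big\{1,\ (d_{ij}/\ell-2)_+\big\}.$$

The *corrector* is the vector field $Z$ on $\Omega^N$ defined by

$$Z\cdot\nabla=\sum_{i<j}\theta_{ij}\,z_M(x_{ij})\cdot\tfrac12(\nabla_i-\nabla_j).$$

Only active pairs contribute, and $\theta_{ij}=1$ for isolated pairs. Neither $\theta_{ij}$ nor $M$ depends on the relative coordinate, so

$$\operatorname{div}Z=\sum_{i<j}\theta_{ij}\operatorname{div}z_M(x_{ij}).$$

Thus (6.1) applies to $Z$. By (3.5), $|Z|^2+\tau^2|\partial_tZ|^2\le C\tau^{-2}N_\ell$. Since $\tau^{-1}\le\rho$, Lemma 4.1 gives

$$|\mathcal A(Z)|+\tau|\mathcal A(\partial_tZ)|\le C\tau^{-1}\langle N_\ell\rangle^{1/2}\|\nabla\Psi\|\le C\delta\rho N.\tag{7.1}$$

**Proposition 7.1.** *We have*

$$\big|\Sigma+\mathcal S(Z)-\mathcal U_{\operatorname{div}u}\big|\le C\tau^{-1}(\mathcal Q+\delta\rho N).$$

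*Proof.* Call a term *admissible* if it is bounded by the right side. We use throughout that $|M|\le C/\tau$ and

$$\nabla_i\otimes\nabla_i+\nabla_j\otimes\nabla_j=2\,\nabla_x\otimes\nabla_x+\tfrac12\,\nabla_c\otimes\nabla_c .$$

*Step 1: the corrector.* The contribution of an active pair to $\mathcal S(Z)$ is $\int\theta_{ij}\,\mathfrak s_{z_M}[\Psi]$, with $\mathfrak s$ acting in $x$, plus terms of two further kinds.

In the first kind, a derivative falls on $\theta_{ij}M$ and is bounded by $C/(\tau\ell)$. Almost everywhere, it is a derivative in $c$ or in the position of the third particle $k$ nearest to $c$. The latter occurs only if $d_{ij}<3\ell$. The midpoints of distinct active pairs are more than $\ell$ apart, so each $k$ occurs for at most $C$ pairs. By (3.5) and Lemma 4.1, these terms add up to at most

$$\frac C{\tau\ell}\sum_{\rm act}\int\Big(|\nabla_x\Psi|+\frac{|\Psi|}{1+r}\Big)\big(|\nabla_c\Psi|+\mathbf 1_{d_{ij}<3\ell}|\nabla_k\Psi|\big)\le C\tau^{-1}\ell^{-1/2}\rho N .$$

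The second kind comes from the forces that the other particles exert on the pair. These particles are at distance more than $\ell$, where $|\nabla v|\le Cv/\ell$. So these terms add up to at most $C\tau^{-1}\ell^{-1}\langle V\rangle$.

For the non-isolated active pairs, (3.5) gives

$$|\mathfrak s_{z_M}[\Psi]|\le C\tau^{-1}\big(|\nabla_x\Psi|^2+v^\sharp|\Psi|^2\big),$$

which is admissible by Lemma 4.3. Up to admissible terms, we have shown that

$$\mathcal S(Z)=\sum_{\rm iso}\int\mathfrak s_{z_M}[\Psi].\tag{7.2}$$

*Step 2: the stress outside the isolated pairs.* If $i$ belongs to no isolated pair, then $D_i=\widetilde D_i$, so its kinetic term in $\Sigma$ is admissible. Assumption 1.1 gives

$$\big|\big(u(x_i)-u(x_j)\big)\cdot\nabla v(x_{ij})\big|\le C\tau^{-1}\big(v+\mathbf 1_{r\le1}\big).$$

By Lemma 4.3, the forces of the non-isolated pairs are admissible as well.

*Step 3: the stress of the isolated pairs.* In the remaining part of $\Sigma$, replace $Du(x_i)$ and $Du(x_j)$ by $Du(c)$, and replace $u(x_i)-u(x_j)$ by $Mx$. By Lemma 4.1, the error is at most $C\tau^{-1}(\ell/\lambda)\rho N$. Then replace $D_i,D_j$ by $\nabla_i,\nabla_j$. The error is at most

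$$C\tau^{-1}\big(\rho^{1/2}\langle N_\ell\rangle^{1/2}\|\nabla\Psi\|+\rho\langle N_\ell\rangle\big)\le C\tau^{-1}\delta\rho N .$$

Up to admissible terms, we obtain

$$\Sigma=\sum_{\rm iso}\int\mathfrak s_{Mx}[\Psi]+Du(c)[\nabla_c\Psi].\tag{7.3}$$

For an isolated pair, $X_i=-X_j=X(x)$. Hence

$$|\nabla_c\Psi|^2+|(\nabla_x-X)\Psi|^2\le C\big(|\widetilde D_i\Psi|^2+|\widetilde D_j\Psi|^2+\rho|\Psi|^2\big).\tag{7.4}$$

So the last term in (7.3) is admissible.

*Step 4: conclusion.* Add (7.2) and (7.3). Since $\mathfrak s_w$ is linear in $w$, what remains is

$$\sum_{\rm iso}\int\mathfrak s_{Mx+z_M}[\Psi].$$

Apply Lemma 3.3 in $x$, with $\operatorname{tr}M=\operatorname{div}u(c)$. The main term is $\mathcal U_{\operatorname{div}u}$. The error is admissible by (7.4) and $\ell^{-4}\langle N_\ell\rangle\le C\ell^{-1}\rho N$. ∎

## 8 Proof of the main theorem

*Proof of Theorem 1.6(b).* The energy is conserved, so the estimates of Sections 4, 5 and 7 hold at every time. Lemma 6.1 and (6.1) give

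$$\frac d{dt}\big(\mathcal M-\mathcal A(Z)\big)=-\big(\Sigma+\mathcal S(Z)-\mathcal U_{\operatorname{div}u}\big)-\mathcal W_{\operatorname{div}u}-\mathcal A(\partial_tZ)-\frac12\int\mathcal R\cdot\widetilde J .$$

The first three terms on the right are each bounded by $C\tau^{-1}\varepsilon(t)\rho N$. For the first, use Proposition 7.1 and (5.1). For the second, apply (5.2) to a constant multiple of $\tau\operatorname{div}u$. For the third, use (7.1).

By (5.3), the last term is at most $\tau^{-1}\mathcal Q+\tau\|\mathcal R\|_\infty^2N$ in absolute value. Integrating in time and using (7.1) once more, we get

$$\varepsilon(t)\le C\varepsilon(0)+CT\,\tau^2\rho^{-1}\|\mathcal R\|_\infty^2+\frac C\tau\int_0^t\varepsilon(t')\,dt' .$$

Grönwall's lemma completes the proof. ∎

## Appendix A. The initial states

Here $v$ may be unbounded. We use a Jastrow state [Ja]. The cancellation between its energy and its norm is estimated in the manner of [Dy].

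Let $f_\nu$ be the scattering solution of $v_\nu$, and put $F_\nu=\min\{f_\nu/f_\nu(\ell),1\}$. Integration by parts gives

$$\int_{B_\ell}2|\nabla F_\nu|^2+v_\nu F_\nu^2=8\pi\ell\,\kappa_\nu(\ell).$$

Let $F$ be a weak limit point of $F_\nu$ in $H^1_{\rm loc}$. Then $0\le F\le1$, and $F=1$ outside $B_\ell$. Lemma 3.1 and lower semicontinuity give

$$\int(1-F^2)\le C\ell^2,\qquad\int|\nabla F|\le C\ell,\qquad\int2|\nabla F|^2+vF^2\le8\pi a+C/\ell .\tag{A.1}$$

**Lemma A.1.** *Let $\psi\in H^1(\Omega)$ satisfy $\int|\psi|^2=N$ and $|\psi|^2\le C\rho$. Let $\Psi$ be the normalized multiple of*

$$\prod_i\psi(x_i)\prod_{i<j}F(x_{ij}).$$

*Then, with $D=\nabla-b-\frac{\mathrm i}2u$,*

$$\mathcal M\le C\|D\psi\|_2^2+4\pi a\big\||\psi|^2-n\big\|_2^2+C\delta\rho N .$$

*Proof.* Let $\mathcal Z_k$ be the squared norm of the unnormalized product with $k\le N$ particles. From $\prod F^2\ge1-\sum(1-F^2)$ we get

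$$\mathcal Z_k\ge N(1-C\rho\ell^2)\,\mathcal Z_{k-1}.$$

Hence $N^k\mathcal Z_{N-k}/\mathcal Z_N\le1+C\rho\ell^2$ for $k\le3$.

Each term of the energy involves at most three distinguished particles. We bound by $1$ every factor $F$ that involves one of them, unless it is differentiated or multiplies its own $v$. The remaining particles then integrate to $\mathcal Z_{N-k}$. This gives

$$\begin{aligned}\sum_i\|D_i\Psi\|^2+\langle V\rangle\le(1+C\rho\ell^2)\Big[&\int\big(|D\psi|+|\psi|\,(|\nabla F|*|\psi|^2)\big)^2\\&+\frac12\int|\psi|^2\,\big((2|\nabla F|^2+vF^2)*|\psi|^2\big)\Big].\end{aligned}$$

By (A.1) and Young's inequality, the right side is at most

$$C\|D\psi\|_2^2+4\pi a\int|\psi|^4+C(\ell^{-1}+\rho\ell^2)\rho N .$$

In the same way, $\varrho\le(1+C\rho\ell^2)|\psi|^2$. Both $\varrho$ and $|\psi|^2$ have integral $N$, so $\|\varrho-|\psi|^2\|_1\le C\rho\ell^2N$. Inserting these bounds in (1.5) proves the lemma. ∎

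For Theorem 1.4 we take $\psi=\varphi(0)$. Then $D\psi=0$ and $|\psi|^2=n$, so $\mathcal M(0)\le C\delta\rho N$.

For Theorem 1.2 we have $b=0$ at $t=0$, but $u$ need not be a gradient. Tile $\Omega$ by equal cubes $B$ with centres $x_B$ and side comparable to $Lh^{1/3}=\rho^{-1/2}h^{-2/3}$. Let $0\le\chi_B\le1$ vanish outside $B$, equal $1$ on the points of $B$ at distance more than $\rho^{-1/2}$ from $\partial B$, and satisfy $|\nabla\chi_B|\le\rho^{1/2}$. Put

$$\psi=c\,\sqrt n\,\sum_B\chi_B\,e^{\frac{\mathrm i}2u(x_B)\cdot(x-x_B)},$$

with $c$ chosen so that $\int|\psi|^2=N$.

The boundary layers fill a fraction $O(h^{2/3})$ of the volume, so $c=1+O(h^{2/3})$. On each cube, $|u-u(x_B)|\le C\rho^{1/2}h^{1/3}$. The square root of a non-negative $C^2$ function on the torus is Lipschitz, so $|\nabla\sqrt n|\le C\rho^{1/2}/L$. Therefore

$$\|D\psi\|_2^2+\big\||\psi|^2-n\big\|_2^2\le Ch^{2/3}\rho N ,$$

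and Lemma A.1 gives $\mathcal M(0)\le C(\delta+h^{2/3})\rho N$.
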